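\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\un}{\mathbf{1}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{\textbf{Sharp large time behaviour of bistable reaction-diffusion equations in weakly random media}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a bistable reaction-diffusion equation in $\RR^N$, $N\ge4$, whose reaction term is perturbed by a weak, isotropic, time independent random field with finite range of dependence. We prove that there is a random travelling front in every direction, and that its position has fluctuations of order one. We then show that, almost surely, every solution issued from a large compactly supported datum converges to these fronts uniformly in $\RR^N$, with a deterministic logarithmic delay and a shift depending on the direction. This carries over to random media a theorem of Roquejoffre and Roussier-Michon for the homogeneous equation.
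\end{abstract}

\section{Introduction}

\subsection{Question under study}
How precisely can an expanding front be described when the medium is disordered? We address this question for
\begin{equation}\label{eq}
\partial_tu=\Delta u+F(x,u),\qquad F(x,u)=f(u)+\e\,\mathfrak a(\omega-x,u)\,u(1-u),\qquad x\in\RR^N .
\end{equation}
The function $f\in C^\infty([0,1])$ has exactly three zeros $0<\theta_0<1$, and
$$f'(0)<0,\qquad f'(\theta_0)>0,\qquad f'(1)<0,\qquad \int_0^1f>0 .$$
For $\e=0$ there is a planar wave $u_*=U_*(x_1-c_*t)$, with $c_*>0$, $U_*(-\infty)=1$, $U_*(0)=\frac12$ and $U_*(+\infty)=0$.

The set of impurities $\omega$ is a Poisson point process of unit intensity in $\RR^N$. The measurable function $\mathfrak a(\omega,u)$ is defined for all locally finite sets $\omega$. It depends only on $u$ and $\omega\cap B_1$, vanishes if this set is empty, and is invariant under orthogonal transformations of $\omega$. The map $(x,u)\mapsto\mathfrak a(\omega-x,u)$ and each of its derivatives are bounded uniformly in $\omega$. An example is the cubic with a random threshold,
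$$F(x,u)=u(1-u)\Big(u-\theta_0+\e\sum_i\varphi(|x-x_i|^2)\Big),\qquad \theta_0<\tfrac12,$$
where $\varphi\in C_c^\infty(-\frac14,\frac14)$ and the $x_i$ are the points of $\omega$ with no neighbour within distance $\frac12$.

Our first result provides the objects that replace the planar waves.

\begin{theorem}\label{thm1}
Let $N\ge4$. There is $\e_0>0$ such that, for $0\le\e\le\e_0$, there are a deterministic speed $c_\e>0$ and, for every unit vector $e$, an entire solution $U_e(t,x,\omega)$ of \eqref{eq}, increasing in time from $0$ to $1$, such that for every $h\in\RR^N$, almost surely,
\begin{equation}\label{cov}
U_e\Big(t+\frac{h\cdot e}{c_\e},x+h,\omega\Big)=U_e(t,x,\omega-h).
\end{equation}
The time at which $U_e(\cdot,x)$ equals $\frac12$ is $x\cdot e/c_\e+\chi_e(x)$, where $\chi_e$ is a centred stationary field with
$$\EE\chi_e(x)^2\le C\e^2,\qquad \EE\exp\big(\Lambda_\e|\chi_e(x)|\big)\le2 .$$
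As $\e\to0$, $c_\e\to c_*$ and $\Lambda_\e\to+\infty$.
\end{theorem}

Let $e(x)$ be the direction of a nonzero point of $\ZZ^N$ nearest to $x$. It is $x/|x|+O(1/|x|)$, and we use it only so that countably many fronts are involved.

\begin{theorem}\label{thm2}
Let $N\ge4$ and $0\le\e\le\e_0$. There are deterministic numbers $D_\e>0$ and $R_*>0$ such that the following holds almost surely. For every compactly supported $u_0$ with $\un_{B_{R_*}}\le u_0\le1$, there is a H\"older continuous function $s^\infty$ on the unit sphere such that the solution of \eqref{eq} with datum $u_0$ satisfies
$$\lim_{t\to+\infty}\ \sup_{x\in\RR^N}\Big|u(t,x)-U_{e(x)}\Big(t-\frac{(N-1)D_\e}{c_\e}\ln t-s^\infty(e(x)),\,x\Big)\Big|=0 .$$
As $\e\to0$, $D_\e\to1/c_*$.
\end{theorem}

The disorder $\e$ is fixed while $t\to+\infty$. The shift $s^\infty$ depends on $u_0$ and $\omega$. The number $D_\e$ is an effective diffusivity along the front.

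\subsection{Relation to existing works}
For $\e=0$, convergence to the wave on the line is due to Fife and McLeod \cite{FML}, the spreading speed in $\RR^N$ to Aronson and Weinberger \cite{AW}, and the logarithmic delay to Uchiyama \cite{U}. After the nearly radial results \cite{Y,Ro}, Roquejoffre and Roussier-Michon \cite{RR} proved convergence to $U_*(|x|-c_*t+\frac{N-1}{c_*}\ln t+s(x/|x|))$, with $s$ Lipschitz. Their theorem is our starting point, and the formula of Theorem \ref{thm2} reduces to theirs when $\e=0$. For convergence in profile in periodic media, see Guo, Hamel and Rossi \cite{GHR}.

Random travelling waves were introduced by Shen \cite{Sh}. For ignition reactions they were constructed on the line by Nolen and Ryzhik \cite{NR}, and in cylinders by Zlato\v s \cite{Z1}. On the line their position typically fluctuates like $\sqrt t$, see Nolen \cite{No}. In $\RR^N$ the known results are of homogenisation type. For ignition reactions, mainly in dimension $N\le3$, Lin and Zlato\v s \cite{LZ} and Zhang and Zlato\v s \cite{ZZ1} locate the front up to $o(t)$, and \cite{ZZ2} gives an algebraic rate. See also \cite{FI} for sharp interface models. To our knowledge, no random travelling front had been constructed for a bistable or ignition equation in a medium that is mixing in several unbounded directions, and the position of the front was not known up to $O(1)$, let alone $o(1)$.

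The condition $N\ge4$ is the one predicted by the theory of Kardar, Parisi and Zhang \cite{KPZ}, in which an interface of dimension at least three stays smooth under weak noise. This is proved for models that reduce to a linear equation, such as directed or stretched polymers and the stochastic heat equation \cite{IS,Bo,IV,DGRZ}. Equation \eqref{eq} has no such reduction. Even for $\e=0$, the Cole--Hopf transform describes the front only approximately \cite{RW}.

\subsection{Strategy of the proofs, organisation of the paper}
Our unknown is the time $T$ at which a given level reaches a given point. Dividing the linearised equation by $\partial_tu$ gives the generator of a diffusion that runs backwards in time along the front. This is the ancestral lineage of population genetics \cite{EP}, and it is in the spirit of the comparison with $\partial_ru$ in \cite{RR}. The influence of an impurity on $T(x)$ is roughly the probability that the diffusion visits it. If the diffusion spreads like a Brownian motion in the transverse directions, the squared influences of the impurities at distance $k$ add up to $k^{-(N-1)/2}$, which is summable when $N\ge4$.

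The difficulty is that the drift of the diffusion depends on the solution, and is under control only if the front is already known to be flat. We prove both facts together, by induction on the distance travelled. The substitute for the Cole--Hopf transform is a pointwise inequality, Lemma \ref{lexp}: after a small correction, both exponentials $e^{\pm K(\tilde T-T)}$ of a difference of arrival times are subsolutions for the generator. It turns a variance bound into an exponential bound, and it shows that the diffusion hardly feels the distant part of the medium. The latter fact gives the independence needed to close the induction. The overall scheme follows the tradition of multiscale analysis \cite{DK,BK,SZ}.

Section 2 is deterministic. Section 3 contains the induction. Both theorems are proved in Section 4, and Section 5 lists some open questions.

\section{Arrival times and preparation of the equations}

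We write $d=N-1$, $x=(x_1,y)$ and $z=(z_1,z')$. The letters $C,c$ denote large and small positive constants. In this section $\omega$ is an arbitrary locally finite set, and $\e$ is small.

\subsection{Steep solutions}
For a solution $0<u<1$, define the \emph{level} $\zeta=\ln\frac u{1-u}$ and the operator $\mathcal A=\partial_t-\Delta-F_u(x,u)$. Fix $\mu>0$ and $M$ such that $F_u\le-\mu$ for $|\zeta|\ge M-1$, and call $\{|\zeta|\le M\}$ the \emph{interface}. If $A$ and then $M$ are large, $\mathcal A(u+Au^2)\le0\le\mathcal A(u-Au^2)$ where $\zeta\le-M$, and the same holds for $1-u$ where $\zeta\ge M$. Since $\mathcal Au_t=0$, a bound $u_t\ge\varkappa$ on the interface for $t_0\le t\le t_1$ implies, for these times,
\begin{equation}\label{tails}
c\varkappa\,u(1-u)-Ce^{-\mu(t-t_0)}\le u_t\le Cu(1-u)+Ce^{-\mu(t-t_0)} .
\end{equation}
The exponentials can be dropped if they are not needed at $t=t_0$.

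We call $u$ \emph{steep} on a set if $C^{-1}\le\zeta_t\le C$ there and each derivative of $\zeta$ is bounded. Away from the boundary of the set the second property follows from the first: by Harnack's inequality $u$ and $1-u$ vary by bounded factors on unit cylinders, and Schauder estimates apply. A \emph{front} is an entire solution that is steep everywhere.

\begin{lemma}\label{lsteep}
Let $A$ be large. The solutions with data $U_*(x_1-b)$, $b\in\RR$, and $U_*(\sqrt{A^2+|x|^2}-A^2)$ are steep on $\{t\ge0\}$, with constants independent of $\omega$, $b$ and $\e$.
\end{lemma}

\proof If $u_0=U_*(\phi)$, then $\Delta u_0+f(u_0)=|U_*'|(c_*|\nabla\phi|^2-\Delta\phi)+(1-|\nabla\phi|^2)f(U_*)$. So in both cases $u_t\asymp u(1-u)$ at $t=0$, and $\zeta(0,\cdot)$ has bounded derivatives. Comparing $u_t$, $u$ and $1-u$ with the heat flows of their data gives $u_t\ge ce^{-Ct}$ on the interface. By \eqref{tails}, it suffices to make this bound uniform in time.

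If this is impossible, there are $\e_k\to0$, solutions $u_k$ and interface points $(t_k,x_k)$ such that $\varkappa_k=\partial_tu_k(t_k,x_k)\to0$ and $\partial_tu_k\ge\varkappa_k/2$ on the interface for $t\le t_k$. Then $t_k\to\infty$. Recentre at $(t_k,x_k)$ and pass to a subsequence. By the strong maximum principle, $u_k$ converges for $t\le0$ to a steady state $0<v<1$ of the homogeneous equation. By Harnack's inequality and \eqref{tails}, $\partial_tu_k/\varkappa_k$ converges to a solution of the linearised equation that is at least $cv(1-v)$ for all $t<0$. Hence $-\Delta-f'(v)$ has no negative Dirichlet eigenvalue in any ball, that is, $v$ is stable.

Liu, Wang, Wei and Wu \cite[Theorem 1.4]{LWWW} prove that bounded stable solutions of $\Delta v+f(v)=0$ in $\RR^N$ are constant, provided that $f$ has finitely many zeros, all nondegenerate, and that the statement is true for $N=1$. The latter holds here, because stable solutions on the line are monotone and $\int_0^1f\ne0$. So $v\equiv\theta_0$, which is unstable. This is a contradiction. \qed

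\subsection{The backward diffusion}
Let $u$ be a front. Its \emph{arrival time} $T(p)$, $p=(x,\zeta)\in\RR^{N+1}$, is the time at which the level at $x$ equals $\zeta$. It has bounded derivatives, and $T_\zeta\asymp1$. We identify $x$ with $(x,0)$, and write $T_*$ for the arrival time of $u_*$, so that $T_*(p)=x_1/c_*+O(|\zeta|)$. Any function of $p$ can be read in the coordinates $(t,x)=(T(p),x)$, and $\nabla$, $\partial_t$ refer to these coordinates. Set
$$\LL=-\partial_t+\Delta+2\nabla\ln u_t\cdot\nabla=-u_t^{-1}\mathcal A(u_t\,\cdot\,),$$
and call $\psi$ \emph{harmonic} if $\LL\psi=0$. The drift and its derivatives are bounded. The diffusion generated by $\LL$ will be called the \emph{path} and written $Z_s=(X_s,\zeta_s)$, with $X_s=(X^1_s,Y_s)$. Its law and expectation when $Z_0=p$ are both denoted by $Q_p$. We have
\begin{equation}\label{path}
T(Z_s)=T(p)-s,\qquad Q_p\sup_{[s,s+1]}e^{|\zeta|}\le C(1+e^{|\zeta_0|-\mu s}),\qquad Q_p\Big(\sup_{[0,s]}|X-x|>Cs\Big)\le Ce^{-s}.
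\end{equation}
The second estimate holds because $1/u_t\asymp e^{|\zeta|}$ and $\LL(1/u_t)=F_u/u_t$. For the same reason, return times to the interface have exponential tails.

\subsection{Comparison of two solutions}
Let $u,\tilde u$ be steep solutions for configurations $\omega,\tilde\omega$, and let $\DD\subset\RR^N$ be a closed set outside which their reaction terms agree. Put
$$w=\tilde T-T,\qquad e_k=|\nabla^kw|,\qquad \mathbf e=e_1+e_2+e_3,\qquad \widehat w(p)=\tfrac34w(p)+\tfrac14\sup_{|p'-p|\le1}w(p').$$
Derivatives and paths are those of $u$. The next two lemmas are local.

\begin{lemma}\label{lexp}
There are a constant $K$ and a function $P$ with $0\le P\le C(e_1^2+e_2^2)$, such that $W_\pm=e^{K(\pm w+P)}$ satisfy
\begin{equation}\label{sub}
\LL W_\pm\ge(c\,\mathbf e^2-C\e\un_\DD)W_\pm .
\end{equation}
Moreover, for every bounded stopping time $\tau$,
\begin{equation}\label{exp}
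e^{Kw(p)}\le Q_p\exp\big(K\widehat w(Z_\tau)+C\e I_\DD(\tau)\big),\qquad I_\DD(\tau)=\un_\DD(X_\tau)+\int_0^\tau\un_\DD(X_s)\,ds,
\end{equation}
and the same holds with $-w$ in place of $w$.
\end{lemma}

\proof Differentiating $\tilde u(t+w,x)=u(t,x)$ gives, with $J=1+w_t\asymp1$,
\begin{equation}\label{eqw}
\LL w=\frac1{u_t}\,\partial_t\Big(\frac{u_t|\nabla w|^2}J\Big)+\frac{J(\tilde F-F)}{u_t}.
\end{equation}
The last term and its derivatives are $O(\e\un_\DD)$. They produce the last term of \eqref{sub}, and we omit them in the computation. The other term is $\mathbf b\cdot\nabla w$, where $\mathbf b$ and its derivatives are bounded and $|\mathbf b|\le C(e_1+|\nabla w_t|)$. So $w$ solves a linear equation with smooth coefficients. Differentiating it, we get $|\nabla w_t|\le C\mathbf e$ and
$$|\LL w|\le Ce_1\mathbf e,\qquad|\LL\nabla w|\le C(e_1+e_2),\qquad|\LL\nabla^2w|\le C\mathbf e .$$
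For matrices $H$, let $\Phi(H)=\lambda\sqrt{\lambda^2+|H|^2}-\lambda^2$. This function is convex, $|\Phi'|\le\min(\lambda,|H|)$, and $\Phi''\ge\frac13$ for $|H|\le\lambda$. Let $P_0=Ae_1^2+\Phi(\nabla^2w)$. Where $e_2>\lambda$ we have $e_3\le Ce_2/\lambda$. So for $A=A(\lambda)$ large,
$$\LL P_0\ge\tfrac14(e_2^2+e_3^2)-C_\lambda e_1^2,\qquad|\nabla P_0|\le C_\lambda e_1+\lambda e_3 .$$
Let $P=\varkappa P_0$ and $v=\pm w+P$, with $\varkappa$ small in terms of $\lambda$. With $C_1$ independent of $\lambda$ and $\varkappa$,
$$\LL v\ge\frac\varkappa8(e_2^2+e_3^2)-\frac{C_1}\varkappa e_1^2,\qquad e_1^2\le8|\nabla v|^2+8\varkappa^2\lambda^2e_3^2 .$$
Take $\lambda^{-2}=128(C_1+1)$ and $K=8(C_1+1)/\varkappa$. Then $\LL v+K|\nabla v|^2\ge c\,\mathbf e^2$, which is \eqref{sub}.

Now fix $p$ and let $\varphi=\sup_{|p'-p|\le1}w(p')-w$. It is nonnegative near $p$ and has bounded derivatives. By Taylor's formula, $|\nabla\varphi|+|\varphi_t|\le C\sqrt\varphi$ and $\nabla^2\varphi\ge-C\sqrt\varphi$ at $p$. By \eqref{eqw}, $\Delta\varphi\le C\sqrt\varphi+C\e\un_\DD$ there. Thus $P_0(p)\le C\varphi(p)+C\e\un_\DD$. For small $\varkappa$ this gives $w+P\le\widehat w+C\e\un_\DD$, and likewise for $-w$. Now \eqref{exp} follows from \eqref{sub} and It\^o's formula. \qed

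\begin{lemma}\label{lTV}
Suppose that, up to a finite stopping time $\tau$, the path of $u$ avoids $\DD$ and stays in a set where $|w-w_0|+e_1+e_2\le\lambda\le1$, with $w_0$ constant. Suppose that on this set $\psi$ is harmonic for $\tilde u$, and that $\psi$ and its derivatives up to order $5$ are bounded by $1$. Then $|Q_p\psi(Z_\tau)-\psi(p)|\le C\lambda$.
\end{lemma}

\proof We may take $w_0=0$. Then $2\le W_++W_-\le2+C\lambda^2$, so \eqref{sub} gives $Q_p\int_0^\tau\mathbf e^2\le C\lambda^2$.

The derivatives attached to $\tilde u$ are $\tilde\partial_t=J^{-1}\partial_t$ and $\tilde\nabla=\nabla-J^{-1}\nabla w\,\partial_t$. As $|w_t|+|\nabla w_t|\le C\mathbf e$, every function $\varphi$ satisfies
$$|(\LL-\tilde\LL)\varphi|\le C\mathbf e\,(|\varphi_t|+|\nabla\varphi|+|\nabla\varphi_t|+|\varphi_{tt}|).$$
Let $d_k=|\tilde\nabla^k\psi|$ and $\mathbf d=d_1+\dots+d_4$. The equation $\tilde\LL\psi=0$ converts time derivatives into space derivatives. Hence $|\LL\psi|\le C\mathbf e\mathbf d$ and, for $0\le k\le3$,
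$$|\LL\tilde\nabla^k\psi|\le C(d_1+\dots+d_k+\mathbf e),\qquad|\nabla\tilde\nabla^k\psi|^2\ge\tfrac12d_{k+1}^2-C\mathbf e^2 .$$
For $A_0\gg A_1\gg A_2\gg A_3=1$, the bounded function $\Pi=\sum_{k\le3}A_kd_k^2$ therefore satisfies $\LL\Pi\ge c\,\mathbf d^2-C\mathbf e^2$. So $Q_p\int_0^\tau\mathbf d^2\le C$, and the Cauchy--Schwarz inequality gives $Q_p\int_0^\tau|\LL\psi|\le C\lambda$. \qed

\subsection{Fronts entering a half-space}
\begin{lemma}\label{lhalf}
If $\omega\subset\{x_1>b\}$, there is a unique front such that
\begin{equation}\label{half}
|T-T_*|(p)\le C\e\min\big(1+(x_1-b)^++|\zeta|,\ e^{C|\zeta|+c(x_1-b)}\big).
\end{equation}
For two such configurations, with $I_\DD$ the total time that the path spends in $\DD$,
\begin{equation}\label{infl}
e^{K|w(p)|}\le Q_pe^{C\e I_\DD}.
\end{equation}
\end{lemma}

\proof Let $u_k$ be the solution equal to $u_*$ at $t=-k$. It is steep, and lies between the functions $u_*(-k+(1\pm C\e)(t+k),x)$. So, for the pair $(u_*,u_k)$, $w$ is bounded on bounded time intervals, and $w=P=0$ at $t=-k$. Hence \eqref{sub} gives \eqref{infl} for this pair, with $\DD=\{x_1\ge b-1\}$. Let $s_0=T_*(p)-b/c_*$. By \eqref{path}, the planar path can be in $\DD$ at time $s$ only if $|\zeta_s|\ge c(s-s_0)-C$. So $Q_p(I_\DD>s)\le Ce^{|\zeta|-c(s-s_0)}$. This gives \eqref{half} for $u_k$, and for a subsequential limit.

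Now take two fronts satisfying \eqref{half}. As $s\to\infty$, $X^1_s\to-\infty$ in probability, and $(X_s^1-b)^+\le C|\zeta_s|$ for large $s$. So $Q_pe^{2K\widehat w(Z_s)}\to1$. Then \eqref{exp} and the Cauchy--Schwarz inequality give \eqref{infl}. The case $\DD=\emptyset$ is uniqueness. \qed

\section{Boundedness of the fluctuations}

In this section $\omega$ is the Poisson process restricted to $\{x_1>0\}$, and $T$ is given by Lemma \ref{lhalf}. Its law is invariant under the isometries of the variable $y$. For a small $\nu>0$, we measure flatness around $z\in\RR^N$ by
$$\rho(z)=\sup_p\big(|T(p)-T_*(p)-n(z_1)|-\nu|p-z|\big),\qquad n(z_1)=\EE(T-T_*)(z).$$
Inserting this definition in \eqref{path} shows that the path is ballistic. If $k\ge C(1+\rho(z)+|p-z|)$, then
\begin{equation}\label{ball}
Q_p\Big(X_s^1\le x_1-\tfrac12c_*s\ \hbox{ and }\ \sup_{[0,s]}|X-x|\le Cs\ \hbox{ for all }s\ge k\Big)\ge1-Ce^{-ck}.
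\end{equation}
Let $\sigma_b$ be the first time at which $X^1\le b$, and let $h_z(p)$ be the $Q_p$-probability that $X$ meets the ball $B(z,2N)$. Set
$$C_r(z)=\{p:\ |x_1-z_1|\le r,\ |y-z'|\le\sqrt r,\ |\zeta|\le r^{1/4}\},$$
$$\alpha=\frac1{200N},\qquad\gamma=\frac\alpha4,\qquad\delta=\frac\gamma{80},\qquad\beta=\frac\gamma{100}.$$
Given a small $\eta>0$, we call the pair $(z,R)$ \emph{good} if the following three properties hold.
\begin{itemize}
\item[(L)] For $p\in C_R(z)$, $\ Q_p\big(\sup_{[0,\sigma_{x_1-4R}]}|Y-y|>R^{1/2+\eta}\big)\le R^{-\ln R}$.
\item[(H)] If $\psi$ is harmonic in $\{x_1>z_1-R\}$ and $\sqrt R\le r\le R/2$, then $\osc_{C_r(z)}\psi\le R^\delta(r/R)^{1/4}\|\psi\|_\infty$.
\item[(G)] If $x_1=z_1+R$, $|y-z'|\le R^2$ and $|\zeta|\le R^{1/4}$, then $h_z(p)\le R^{-5/4}$.
\end{itemize}

\begin{theorem}\label{tmain}
There are $q,\eta,R_0,\nu,\e_0$ such that, for $\e\le\e_0$ and every integer $S\ge0$,
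$$(\HH_S)\qquad\left\{\begin{array}{ll}\EE e^{\rho(z)/\nu}\le2&\hbox{if }z_1\le S,\\[1mm]
\PP\big((z,R)\hbox{ is not good}\big)\le R^{-q}&\hbox{if }R\ge R_0,\ z_1+10R\le S .\end{array}\right.$$
\end{theorem}

The proof is an induction on $S$. The parameters are chosen in the following order: a large integer $q=q(N)$, then $\eta$ (in Section \ref{sconcl}), then $R_0$, a larger scale $R_1$, then $\nu$, and finally $\e_0$. The constants $C,c$ do not depend on $R_1,\nu,\e,S$.

\subsection{The first scales}
\begin{lemma}\label{lfirst}
$(\HH_0)$ holds. If $(\HH_S)$ holds, $z_1\le S$ and $R_0\le R\le R_1$, then $(z,R)$ is good with probability at least $1-R^{-q}$.
\end{lemma}

\proof Consider first $u_*$. Then $Y$ is a Brownian motion, independent of $\zeta_s$. The latter is a one-dimensional diffusion which, by the Lyapunov bound in \eqref{path}, is within $Ce^{|\zeta_0|-cs}$ of its invariant law in total variation. So (L) holds with the bound $Ce^{-cR^{2\eta}}$. Running the paths from $C_r(z)$, $r\le cR$, back to the common time $T_*(z)-R/(2c_*)$ gives (H) with the factor $C\sqrt{r/R}$. In (G), up to a probability $Ce^{-c\ln^2R}$, the ball can only be met in a time window of length $\ln^2R$ situated at $s\asymp R$. So $h_z\le CR^{-d/2}\ln^2R$. Since $d\ge3$, all three properties hold with room to spare for $R\ge R_0$.

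Now consider $T$, and suppose $\rho(z)\le1$. By \eqref{ball}, up to an error $Ce^{-cR}$, the three properties only involve the path up to time $CR$. (In (G) with $|y-z'|\gg R$, the ball can only be met at a level of order at least $R$, which is equally unlikely.) By Girsanov's formula they persist if the drift is within $Ce^{-cR}$ of a planar one on a set that the planar path leaves before time $CR$ with probability at most $Ce^{-cR}$. If $z_1+10R\le0$, this follows from \eqref{half}, which also gives $\rho(z)\le C\e$ for $z_1\le0$. If $R\le R_1$ and $\nu$ is small, it follows by interpolation on the event $\{\rho(z)\le\sqrt\nu\}$, whose probability is at least $1-2e^{-1/\sqrt\nu}$. \qed

\subsection{The flatness estimate}
For $v\in\ZZ^N$, a superscript $v$ means that $\omega$ has been resampled in the unit cube centred at $v$. We use the $L^m$ form of the Efron--Stein inequality \cite[Theorem 2]{BBLM}: for a function $\Psi$ of $\omega$ and $m\ge2$,
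\begin{equation}\label{ES}
\|\Psi-\EE\Psi\|_{L^m}^2\le C_m\Big\|\sum_v(\Psi^v-\Psi)^2\Big\|_{L^{m/2}} .
\end{equation}
Let $\DD=\overline B(v,N)$. The path can be in $\DD$ at time $s$ only if $|\zeta_s|\ge c|s-T(p)+T(v)|-C$. So $Q_pe^{cI_\DD}\le Ce^{|\zeta|}$. By \eqref{infl} and H\"older's inequality,
\begin{equation}\label{gv}
K|T^v-T|(p)\le g_v(p):=Q_pe^{C\e I_\DD}-1\le C\e\,e^{|\zeta|/100}h_v(p)^{0.99}.
\end{equation}

\begin{lemma}\label{lsum}
Assume $(\HH_S)$. If $x_1\le S+L$, $|\zeta|\le L$, $k\ge1$ and $1\le m\le q/(3N)$, then
$$\Big\|\sum_{|v-x|\ge k}h_v(p)^{1.95}\Big\|_{L^m}\le C_Lk^{-1/6}.$$
In particular, $\operatorname{Var}T(p)\le C_L\e^2$.
\end{lemma}

\proof It suffices to treat the shell $k\le|v-x|<2k$ with $k$ large. Pick $z$ with $z_1\le S$ and $|x-z|\le L$, and suppose $\rho(z)\le\sqrt k$. By \eqref{ball}, $h_v(p)\le Ce^{-ck}$ unless $x_1-v_1\ge ck$. For the remaining $v$, the pairs $(v,ck/20)$ are covered by $(\HH_S)$. If they are all good, (G) and the Markov property give $h_v(p)\le Ck^{-5/4}$. Also $\sum h_v(p)\le Ck$ over the shell, because the path leaves it for good in time $Ck$ and meets on average $C$ balls per unit time. So the sum over the shell is at most $Ck^{1-0.95\cdot5/4}\le Ck^{-1/6}$. The excluded event has probability at most $Ck^{N-q}$, and on it the sum is at most $Ck^N$. The variance bound follows from \eqref{ES} and \eqref{gv}. \qed

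\begin{proposition}\label{pflat}
Assume $(\HH_S)$. For $x_1\le S+1$ we have $\EE\exp(\Lambda_\e|T(x)-\EE T(x)|)\le2$, where $\Lambda_\e$ is independent of $S$ and tends to $+\infty$ as $\e\to0$. If $\e$ is small, $\EE e^{\rho(x)/\nu}\le2$.
\end{proposition}

\proof All limits are taken as $\e\to0$, uniformly in the points and in those $S$ for which $(\HH_S)$ holds.

\emph{Step 1. For every $L$ and $z_1\le S$, $\sup_{|p-z|\le L}|T-T_*-n(z_1)|\to0$ in probability.} Along a subsequence of any sequence of parameters, the equi-Lipschitz functions $\EE T(z+\cdot)-\EE T(z)$ converge to some $T_\infty(x_1,\zeta)$. By Lemma \ref{lsum}, $T(z+\cdot)-\EE T(z)$ converges to it in probability. So $T_\infty$ is the arrival time of a one-dimensional front $u_\infty$ of the homogeneous equation. Since $\EE\rho\le\nu$, we have $|(T_\infty-T_*)(p)-(T_\infty-T_*)(\bar z)|\le\nu(1+|p-\bar z|)$ whenever $\bar z_1\le0$. Up to translations, the profiles $u_\infty(t,\cdot)$, $t\le0$, thus lie in a compact family of front-like data. The convergence to a wave proved in \cite{FML} is uniform on such a family. Starting from $t\to-\infty$, we find that $u_\infty$ is a wave, so $T_\infty=T_*$. By uniform integrability we also get $n(b')-n(b)\to0$ for $b\le S$ and $|b'-b|\le2$.

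\emph{Step 2. Conditional estimates.} By \eqref{half} we may assume $x_1\ge0$. Let $0\le b\le\min(x_1,S)$. Let $\mathcal F_b$ be the $\sigma$-field generated by $\omega\cap\{x_1>b\}$, and $T_b$ the front of that configuration. We claim that, uniformly in the configuration,
\begin{equation}\label{BMO}
\EE\big[\,|T(x)-T_b(x)-n(b)|\ \big|\ \mathcal F_b\big]\to0,\qquad T_{b-1}(x)-T_b(x)\to0 .
\end{equation}
Run the path of $T_b$ from $x$ until the time $s_0=T_b(x)-b/c_*+1$, and let $\DD=\{x_1\le b+1\}$. By \eqref{half}, $|X^1_{s_0}-b|\le C(1+|\zeta_{s_0}|)$, and $X_s\in\DD$ requires $|\zeta_s|\ge c(s_0-s)-C$. So
$$\Xi=I_\DD(s_0)+|X_{s_0}^1-b|+|\zeta_{s_0}|$$
satisfies $Q_xe^{c\Xi}\le C$ for every configuration. With \eqref{exp} and \eqref{half}, this proves the second claim.

For the first one, let $\tilde T$ be obtained from $T$ by resampling $\omega\cap\{x_1>b\}$. It has the law of $T$, and is independent of $\mathcal F_b$ and of the path. Let $z=(b,Y_{s_0})$. By \eqref{infl} and \eqref{ball}, applied to the path of $\tilde T$, we have $|T-\tilde T|(p)\le C\e(1+\tilde\rho(z)+|p-z|)$. So \eqref{exp} and \eqref{half} give
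$$e^{K|T(x)-T_b(x)-n(b)|}\le Q_x\exp\Big(K\sup_{|p-Z_{s_0}|\le1}|\tilde T-T_*-n(b)|+C\e(1+\tilde\rho(z)+\Xi)\Big).$$
Given $\mathcal F_b$, the exponent tends to $0$ in probability by Step 1, and it is at most $2K\tilde\rho(z)+C\nu(1+\Xi)$. By uniform integrability, the conditional expectation of the right-hand side tends to $1$. This proves \eqref{BMO}.

Consider the martingale $M_b=\EE[T(x)|\mathcal F_b]$, where the integer $b$ decreases from $\lfloor\min(x_1,S)\rfloor$ to $0$. By \eqref{BMO} and \eqref{half}, there is $\lambda\to0$ such that its first value is within $\lambda$ of $\EE T(x)$, its jumps are at most $\lambda$, and $\EE[|T(x)-M_b|\,|\mathcal F_b]\le\lambda$. By the John--Nirenberg inequality for martingales \cite{Ga}, these bounds imply $\EE\exp(c|T(x)-\EE T(x)|/\lambda)\le2$.

\emph{Step 3. The bound on $\rho$.} Let $\Delta(x)=\sup_{|p-x|\le M+2N}|T-T_*-n(x_1)|$. It exceeds $|T(x)-\EE T(x)|$ by a bounded quantity that tends to $0$ in probability. After decreasing $\Lambda_\e$, which still tends to infinity, we have $\EE e^{\Lambda_\e\Delta(x)}\le2$ for $x_1\le S+1$. Let $z_1\le S+1$ and
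$$A=\sup\{\Delta(x)-\nu^2|x-z|:\ x\in z+\ZZ^N,\ x_1\le z_1\}.$$
For small $\e$, $\EE e^{\Lambda_\e A}\le C$, and $|n(x_1)-n(z_1)|\le\nu^2|x-z|$ for these $x$. Apply \eqref{exp} to the pair $(T_*,T)$, stopping the planar path when it enters the interface within $\{x_1\le z_1\}$. The variable $\tau+|X_\tau-z|-C(1+|p-z|)$ has an exponential tail, and \eqref{half} justifies the use of this unbounded $\tau$. We obtain $|T-T_*-n(z_1)|(p)\le A+C\nu^2(1+|p-z|)$ for all $p$. So $\rho(z)\le A+C\nu^2$ and $\EE e^{\rho(z)/\nu}\le C^{1/(\nu\Lambda_\e)}e^{C\nu}\le2$. \qed

\subsection{The Gaussian estimates}
A quantity depending on a scale $\ell$ is \emph{negligible} if it is $O(\ell^{-A})$ for every $A$. An event is \emph{likely} if it fails with probability at most $C\ell^{-q'}$, where $q'$ depends only on $q$ and $N$ and tends to infinity with $q$. Set
$$V(z_1,\ell)=d^{-1}\,\EE Q_z|Y_{\sigma_{z_1-\ell}}-z'|^2 .$$

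\begin{lemma}\label{lmom}
Assume $(\HH_S)$ and $z_1+10\ell\le S$. It is likely that, for all $p$ with $|x-z|\le N$ and $|\zeta|\le\ell^{1/8}$, the displacement $\xi=Y_{\sigma_{z_1-\ell}}-y$ satisfies
\begin{equation}\label{mom}
|Q_p\xi|\le\ell^{(1-\alpha)/2},\qquad|Q_p(\xi\otimes\xi)-V(z_1,\ell)\,\mathrm{Id}|\le\ell^{1-\alpha/2}.
\end{equation}
Moreover,
\begin{equation}\label{add}
|V(z_1,2\ell)-V(z_1,\ell)-V(z_1-\ell,\ell)|\le C\ell^{1-\alpha/3},
\end{equation}
and $\ell/c_*\le V(z_1,\ell)\le3\ell/c_*$ for all large dyadic $\ell$.
\end{lemma}

\proof Let $\psi$ be a deterministic function with $\|\psi\|_{C^{12}(\RR^d)}\le1$. Let $\sigma=\sigma_{z_1-\ell}$ and $\Psi(p)=Q_p\psi(Y_\sigma)$. By Schauder estimates, $\Psi$ and $\Psi^v$ have bounded derivatives up to order $5$ in $\{x_1\ge z_1-\ell\}$.

\emph{Step 1. We show that}
\begin{equation}\label{sens}
|\Psi^v-\Psi|(p)\le Ce^{|\zeta|/100}h_v(p)^{0.98}.
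\end{equation}
Let $w=T^v-T$ and $g=g_v$. Outside $\overline B(v,N)$ the function $g$ is positive and harmonic, and $w$ solves the linear equation \eqref{eqw}. Take a point $(t,x)$ with $|x-v|\ge2N$ and $g=g(t,x)\le1$, and let $\tau=g^{1/100}$. By Harnack's inequality, \eqref{gv}, and interior estimates at scale $\sqrt\tau$, we have $e_1+e_2\le Cg/\tau$ at the points $(t-j\tau,x)$, $1\le j\le100$. The hundredth differences in time of $\nabla w$ and $\nabla^2w$, with step $\tau$, are $O(\tau^{100})$. Hence $|w|+e_1+e_2\le Cg^{0.99}$ at $(t,x)$.

For $j\ge0$, let $\tau_j$ be the minimum of $\sigma$ and of the first time at which $g\ge2^{-j}$ or $|X-v|\le2N$. We have $\Psi(p)-\Psi^v(p)=Q_p[\Psi^v(Z_\sigma)-\Psi^v(Z_0)]$, and we split this increment at the times $\tau_j$. The interval $[\tau_{j+1},\tau_j]$ is trivial if $2^{-j}\le g(p)$. Otherwise it is nontrivial with probability at most $2^{j+1}g(p)$, and by Lemma \ref{lTV} its conditional contribution is at most $C2^{-0.99j}$. The interval $[\tau_0,\sigma]$ is nontrivial with probability at most $g(p)+h_v(p)$. The sum is at most $C(g(p)^{0.99}+h_v(p))$, and \eqref{gv} gives \eqref{sens}.

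\emph{Step 2. The cubes near $z$.} Let $|v-z|\le\ell^{1/(10N)}$ and $s=\ell^{1/5}$. Suppose that $\rho(z)\le\ell^{1/10}$ and that $(z,\ell)$ is good for $\omega^v$. Up to a negligible probability, $s<\sigma$, $Z_s\in C_{\sqrt\ell}(z)$, and the path avoids $B(v,2N)$ after time $s$. So, up to a negligible error,
$$\Psi(z)-\Psi^v(z)=Q_z[\Psi^v(Z_s)-\Psi^v(z)]+Q_z[(\Psi-\Psi^v)(Z_s)].$$
The first term is $O(\ell^{-1/10})$ by (H). The second is negligible, by \eqref{sens} and H\"older's inequality.

\emph{Step 3.} By Steps 1 and 2 and Lemma \ref{lsum}, the $L^m$ norm of $\sum_v(\Psi^v-\Psi)(z)^2$ is at most $C\ell^{-1/10}+C\ell^{-1/(60N)}$ for $m\le q/(3N)$. By \eqref{ES} and (H), it is likely that $|\Psi(p)-\EE\Psi(z)|\le\ell^{-\alpha}$ for all the points $p$ of the statement. Apply this to the monomials of degree one and two in $(Y_\sigma-z')/\ell^{1/2+\eta}$, multiplied by a radial cutoff. By (L) and \eqref{ball}, removing the cutoff does not matter. By symmetry, the mean first moment vanishes and the mean second moment is scalar. This gives \eqref{mom}, as $\eta\ll\alpha$.

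The Markov property at $\sigma$, with \eqref{mom} and (L), gives \eqref{add}. Fix a large dyadic $\ell_0$. If $\nu$ is small, then as in Lemma \ref{lfirst}, $V(b,\ell_0)/\ell_0$ is close to its planar value for all $b\le S$, hence close to $2/c_*$. The relative errors in \eqref{add} are summable over dyadic scales, which gives the last assertion. \qed

We call a configuration \emph{flat at $(z,R)$} if $\rho(x)\le\eta^2\ln R$ whenever $|x-z|\le2R^3$ and $x_1\le z_1+4R$. We call it \emph{regular at $(z,R)$} if, in addition, the following holds for all
$$\bar z\in\mathcal R:=\{|x-z|\le R^3,\ x_1\le z_1+3R\},\qquad R^{1/20}\le r\le R/2,$$
and all $p,p'\in C_{r/4}(\bar z)$ with levels in $[-\ln^2R,\ln^2R]$, where $\sigma=\sigma_{\bar z_1-r}$.
\begin{itemize}
\item[(a)] $Q_p(\sup_{[0,\sigma]}|Y-y|>\lambda\sqrt r)\le C_*e^{-\lambda^2/C_*}+\exp(-\ln^{3/2}R)$ for $0\le\lambda\le\ln R$.
\item[(b)] $Q_p(|Y_\sigma-y_0|\le\sqrt s)\le C_*(s/r)^{d/2}+r^{-\beta}$ for all $y_0$ and $s$.
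\item[(c)] $|\psi(p)-\psi(p')|\le(C_*\sqrt{s/r}+r^{-\beta})\|\psi\|_\infty$ if $p,p'\in C_s(\bar z)$ and $\psi$ is harmonic in $\{x_1>\bar z_1-r\}$.
\end{itemize}

\begin{proposition}\label{preg}
Assume $(\HH_S)$, $z_1+10R\le S+1$ and $R\ge R_1$. For some $C_*$ depending only on $N$ and $c_*$, $\omega$ is flat at $(z,R)$ with probability at least $1-R^{-2q}$, and regular with probability at least $1-R^{-100N}$.
\end{proposition}

\proof The function $\rho$ is Lipschitz, so flatness fails with probability at most $CR^{3N-\eta^2/(2\nu)}$. Suppose also that (L), (H) and \eqref{mom} hold at all lattice points of $\{|x-z|\le2R^3,\ x_1\le z_1+4R\}$ and all dyadic scales in $[R^{1/30},R/2]$. We fix $q$ so large that this fails with probability at most $R^{-101N}$.

Let $\ell\asymp r^{1-\gamma}$ be dyadic, and cut the path when it first meets the hyperplanes $x_1\in\ell\ZZ$. There are at most $Cr^\gamma$ pieces. Up to a probability $Ce^{-c\ln^2R}$, each piece moves laterally by at most $\ell^{1/2+\eta}$, and each complete piece starts at a point where \eqref{mom} holds. The conditional means add up to $O(r^{1/2-\gamma})$, and the conditional variances to at most $C_*r$. Freedman's inequality \cite{Fr} says that a martingale with jumps at most $b$ and total conditional variance at most $v$ exceeds $A$ with probability at most $\exp(-A^2/(2v+2bA))$. This gives (a).

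Next, replace the complete pieces one at a time by Gaussian variables, as in Lindeberg's proof of the central limit theorem. The main error comes from the third moments, and is $O(r^\gamma\ell^{3/2+3\eta}r^{-3/2})$. So, if $r/4\le x_1-b\le2r$,
\begin{equation}\label{CLT}
|Q_p\psi(Y_{\sigma_b})-(\mathcal N_v*\psi)(y)|\le r^{-\gamma/3}\max_{k\le3}r^{k/2}\|\nabla^k\psi\|_\infty .
\end{equation}
Here $\mathcal N_v$ is the centred Gaussian law of covariance $v\,\mathrm{Id}$, and $v\asymp r$ is the sum of the numbers $V$ of these pieces. If $\psi$ is smooth at scale $\sqrt{s_0}$, with $s_0=r^{1-\gamma/10}$, the error is $O(r^{-\gamma/6})$. A bump function at scale $\sqrt{\max(s,s_0)}$ gives (b).

For (c), let $\|\psi\|_\infty=1$ and $b=\bar z_1-r/2$. By (H) at a dyadic scale in $[r/8,r/4]$, the restriction of $\psi$ to $\{x_1=b,\ |\zeta|\le\ln^2R\}$ is, in the relevant range of $y$, within $Cr^{\delta-\gamma/40}=Cr^{-\gamma/80}$ of a function of $y$ that is smooth at scale $\sqrt{s_0}$. Apply \eqref{CLT} to this function. The Gaussian laws attached to $p$ and $p'$ are within $C_*(\sqrt{s/r}+\ell/r)$ of each other in total variation. \qed

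\subsection{The oscillation estimate}
Call a point \emph{low} if $|\zeta|\le10\ln R$. We will use the following consequences of \eqref{path} and \eqref{ball} without further mention. Each holds with $Q_p$-probability at least $1-R^{-7}$. First, $|\zeta_s|\le|\zeta_0|+10\ln R$ for $s\le R^2$, and $Z_s$ is low for $C|\zeta_0|\le s\le R^2$. Second, if the configuration is flat, $x\in\mathcal R$ and $|\zeta_0|\le30\ln R$, then the path covers any distance up to $CR$ before time $R^2$, and never enters $\{X^1>x_1+\frac12\ln^2R\}$. Define
$$C_s^-(\bar z)=\{-s\le x_1-\bar z_1\le0,\ |y-\bar z'|\le\sqrt s,\ |\zeta|\le30\ln R\}.$$

\begin{lemma}\label{losc}
There is $\iota\in(0,1)$, depending only on $C_*$ and $K$, with the following property. Let $\theta\in(0,1)$, let $R$ be large, and let the front $u$ be regular at $(z,R)$. Let $\bar z\in\mathcal R$ and $R^{1/20+\theta}\le r\le R/2$. Suppose that $\tilde u$ is steep and solves the same equation as $u$ in
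$$\mathcal B=\{-r\le x_1-\bar z_1\le\ln^2R,\ |y-\bar z'|\le\sqrt r\ln R,\ |\zeta|\le50\ln R\}.$$
If $\osc_{\mathcal B}w\le\iota\theta\ln R$, then the oscillation of $w$ on $C^-_{rR^{-\theta}}(\bar z)$ is at most $R^{-\iota\theta}$.
\end{lemma}

\proof We use an iteration with tails, as in \cite{Si}. Take $L$ large and $\varsigma$ small. Let $s_j=L^{-2j}r$, $C^0=\mathcal B$, and $C^j=C^-_{s_j}(\bar z)$ for $j\ge1$. We construct nested intervals $[m_j,M_j]\supset w(C^j)$ whose lengths satisfy
$$\Omega_0=\iota\theta\ln R,\qquad\Omega_{j+1}=\Omega_j-\varsigma o_j,\qquad o_j=\min(1,\Omega_j),$$
as long as $s_{j+1}\ge rR^{-\theta}$ and $\Omega_j\ge1/R$. About $\theta\ln R/(2\ln L)$ steps are available, so this proves the lemma for small $\iota$.

Suppose the intervals are known up to index $j$. From $p\in C^{j+1}$, run the path until it meets $\{x_1=\bar z_1-s_j/L\}$ or comes within distance $1$ of $\partial\mathcal B$. Discard an event of probability $CR^{-7}$, whose contribution to \eqref{exp} is at most $Ce^{K\Omega_0}R^{-7}\le R^{-6}$ relative to $e^{KM_j}$. Then the path ends at a low point of the hyperplane. By (a), the unit ball around this point fails to lie in $C^{j-i}$ with probability at most $C\exp(-L^{2i+1}/C)$. On $C^{j-i}$, if $\varsigma$ is small,
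$$e^{K(w-M_j)}-1\le e^{K(\Omega_{j-i}-\Omega_j)}-1\le2^io_j .$$
By (c), the laws of the endpoint for the various $p\in C^{j+1}$ are within $C/\sqrt L$ of each other in total variation. So one of the two halves of $[m_j,M_j]$, say the lower one, has the following property. For every $p\in C^{j+1}$, with probability at least $\frac14$, $w(Z_\tau)$ lies in this half and the unit ball around $Z_\tau$ lies in $C^j$. On this event $\widehat w(Z_\tau)\le M_j-\frac38\Omega_j$. By \eqref{exp},
$$e^{K(w(p)-M_j)}\le1-c\,o_j+Co_j/L+R^{-6},$$
where $c$ and $C$ depend only on $C_*$ and $K$. So we may take $M_{j+1}=M_j-\varsigma o_j$ and $m_{j+1}=m_j$. For the upper half, use $-w$. \qed

\subsection{Conclusion}\label{sconcl}
Assume $(\HH_S)$. By Lemma \ref{lfirst} and Proposition \ref{pflat}, it remains to show that a pair $(z,R)$ with $R\ge R_1$ and $z_1+10R\le S+1$ is good with probability at least $1-R^{-q}$. The exponent $100N$ in Proposition \ref{preg} is much smaller than $q$, and we recover the loss from independence.

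Let $A_1,A_2,\dots$ be at most $R$ disjoint sets. Let $\omega_j$ be equal to $\omega$ in $A_j$, and elsewhere to an independent copy of $\omega$, a different one for each $j$. The $\omega_j$ are independent and have the law of $\omega$. So
\begin{equation}\label{ind}
\PP\big(\hbox{at least $q$ of the $\omega_j$ are not regular at }(z,R)\big)\le R^{-99Nq}.
\end{equation}
We shall use at most $R^{3N}$ such families. Outside an event of probability $R^{-q}$, $\omega$ is flat and each family has fewer than $q$ irregular members. We show that $(z,R)$ is then good.

When $\omega_j$ is regular, we take its front as $u$ and that of $\omega$ as $\tilde u$. We call their paths the \emph{reference path} and the \emph{true path}. Both configurations are flat, with the same function $n$, so
\begin{equation}\label{amp}
|w|\le3\eta^2\ln R\qquad\hbox{for }x\in\mathcal R,\ |\zeta|\le50\ln R .
\end{equation}
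We now fix $\eta$. Let $J=\lceil4N/\iota\rceil+4$ and $m_0=2J(q+2)$. Choose $a$, with $1/a$ an integer, such that $m_0a\le\delta/2$ and $a\le\beta/(100N)$. Then take $\eta\le\iota a/(1000(K+1))$. By \eqref{amp}, Lemma \ref{losc} applies with any $\theta\ge\eta/100$.

\medskip\noindent{\bf Proof of (L).} We prove more, namely that the true path satisfies
\begin{equation}\label{Lplus}
Q_p\Big(\sup_{[0,\sigma_{x_1-4r}]}|Y-y|>r^{1/2+\eta}\Big)\le R^{-\ln R}
\end{equation}
for $R^{1/10}\le r\le R$, $|x-z|\le3R^2$, $x_1\le z_1+R$ and $|\zeta|\le r^{1/4}$. Let $y_0$ be a point of $\ZZ^d$ nearest to $y$, and let $W=\lceil10\sqrt r\ln R\rceil$. Use the family
$$A_j=\RR\times\{jW\le|\,\cdot-y_0|<(j+1)W\},\qquad1\le j\le j_0=\lfloor r^{1/2+\eta}/(4W)\rfloor .$$
Let $\omega_j$ be regular. Let $\bar p=(\bar x,\bar\zeta)$ be a low point within $W/10$ of the middle surface of $A_j$, with $|\bar x-x|\le Cr$ and $\bar x_1\le z_1+2R$. Set $\theta=\eta/100$ and $s=rR^{-\theta}/4$. By Lemma \ref{losc}, with length $r/4$ and centre $(\bar x_1+s/2,\bar y)$, the oscillation of $w$ is at most $R^{-\iota\theta}$ on the tube of length $s$ and radius $\sqrt s$ centred at $\bar x$, at levels up to $30\ln R$.

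Let $s'=s/\ln^3R$. Let $\psi$ be the probability that the true path meets $\{X^1=\bar x_1-s'\}$ before $|Y-\bar y|$ reaches $\sqrt s$. It is harmonic for $\tilde u$, and smooth up to this hyperplane away from the lateral boundary. By (a), the reference path from $\bar p$ meets the hyperplane while staying well inside the tube, with probability close to $1$. By Lemma \ref{lTV}, $\psi(\bar p)$ is close to $1$ as well.

Outside an event of probability $C\exp(-cr^{1/4})$, the true path from $p$ satisfies $\sigma_{x_1-4r}\le Cr$, and until then $|\zeta|\le2r^{1/4}$, $|X-x|\le Cr$ and $X^1\le x_1+Cr^{1/4}$. Suppose it reaches the middle surface of a regular shell at such a point. With conditional probability at least $\frac12$, it becomes low within distance $Cr^{1/4}$, then advances by $s'$ inside the shell, and so spends a time $cs'$ there. Therefore, except with probability $Ce^{-cj_0}$, crossing all the shells takes a time at least $cj_0s'\ge r^{1+\eta/2}$. This exceeds $Cr$, and \eqref{Lplus} follows.

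\medskip\noindent{\bf Comparison in annuli.} Let $r_k=R^{ka}$ and
$$\mathcal B_k=\{|x_1-z_1|\le4r_k,\ |y-z'|\le2\sqrt{r_k}\ln R\},\qquad A_k=\mathcal B_{k+J}\setminus\mathcal B_{k-J}.$$
These annuli are disjoint when $k$ runs through a residue class modulo $2J$. Call $k$ \emph{useful} if $r_{k-J}\ge R^{1/10}$, $r_{k+J}<R$ and $\omega_k$ is regular. All but at most $m_0$ of the integers in $[1/(10a),1/a]$ are useful. For a useful $k$, we claim that there is a constant $w_0$ such that
\begin{equation}\label{ann}
|w-w_0|\le R^{-2Na}\ \hbox{ on }\ \mathcal U_k=\{r_{k-1}\le|x_1-z_1|\le r_{k+1},\ |y-z'|\le\sqrt{r_{k+2}},\ |\zeta|\le30\ln R\}.
\end{equation}
Apply Lemma \ref{losc} with $\bar z=(z_1-r_{k-1},z')$, $r=r_{k+J}$ and $\theta=(J-3)a$. It gives $|w-w_0|\le R^{-4Na}$ on $C^-_{r_{k+3}}(\bar z)$, which contains the part of $\mathcal U_k$ where $x_1<z_1$.

From a point of the other part, run the reference path to $\{x_1=z_1-r_k\}$. Stop it earlier if it comes within distance $3$ of $\partial A_k$, or if $|\zeta|$ reaches $49\ln R$. By (a), up to a probability $CR^{-7}$, it can approach $\mathcal B_{k-J}$ only if it first meets $\{x_1=z_1+5r_{k-J}\}$ within $7\sqrt{r_{k-J}}\ln R$ of the axis. By (b), this has probability at most
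$$C(R^{-(J-1)a}\ln^2R)^{d/2}+R^{-\beta/20}\le R^{-4Na}.$$
Otherwise it ends well inside $C^-_{r_{k+3}}(\bar z)$, again up to $CR^{-7}$. By \eqref{amp} we always have $e^{K|w-w_0|}\le R^{Na}$. So \eqref{exp} gives \eqref{ann}. By interior estimates for \eqref{eqw}, Lemma \ref{lTV} applies well inside $\mathcal U_k$, with $\lambda=CR^{-2Na}$.

\medskip\noindent{\bf Proof of (H).} Let $\psi$ be harmonic for the true front in $\{x_1>z_1-R\}$, with $|\psi|\le1$. Let $O_k$ be its oscillation on $C_{r_k}(z)$, and let $k$ be useful. By \eqref{Lplus}, up to a probability $CR^{-7}$, the true path from $C_{r_k}(z)$ meets $\{x_1=z_1-2r_k\}$ at a low point with $|y-z'|\le2r_k^{1/2+\eta}$. From such a point $p$, run the reference path over a distance $r_{k+1}/\ln^3R$. Up to $CR^{-7}$, it stays well inside $\mathcal U_k\cap C_{r_{k+1}}(z)$, where the derivatives of $\psi$ are at most $CO_{k+1}$. By Lemma \ref{lTV}, $\psi(p)$ is the mean of $\psi$ at the endpoint, up to $CR^{-2Na}O_{k+1}+CR^{-7}$. Apply (c) to this mean, with $s=4r_k^{1+2\eta}$, after truncating $\psi$ to its range on $C_{r_{k+1}}(z)$. We get
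$$O_k\le R^{-a/3}O_{k+1}+CR^{-7}.$$
For the other $k$, $O_k\le O_{k+1}$. Hence $\osc_{C_r(z)}\psi\le CR^{m_0a}(r/R)^{1/3}$ for $r\ge\sqrt R$, which implies (H).

\medskip\noindent{\bf Proof of (G).} Let $G_k$ be the supremum of the true $h_z$ on
$$\{r_k\le x_1-z_1\le R,\ |y-z'|\le R^2,\ |\zeta|\le r_k^{1/4}\},\qquad r_k\ge R^{1/10}.$$
By \eqref{Lplus}, $h_z\le CR^{-7}$ at low points with $0\le x_1-z_1\le2r_k$ and $2r_k^{1/2+\eta}\le|y-z'|\le2R^2$. So $G_{k+1}$ is at most $CR^{-7}$ plus the supremum of $h_z$ over the low points $p$ with
$$x_1=z_1+r_{k+1}/2,\qquad|y-z'|\le2r_{k+1}^{1/2+\eta}.$$
In particular $G_{k+1}\le G_k+CR^{-7}$.

If $k$ is useful, run the reference path from such a $p$ to $\{x_1=z_1+2r_k\}$. Up to $CR^{-7}$ it stays well inside $\mathcal U_k$, in a region where $h_z$ and its derivatives are at most $CG_k$. At its endpoint, $h_z\le CR^{-7}$ unless $|y-z'|\le2r_k^{1/2+\eta}$. Lemma \ref{lTV} and (b) give
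$$G_{k+1}\le C\big(R^{(2\eta-a)d/2}+R^{-\beta/20}+R^{-2Na}\big)G_k+CR^{-7}\le R^{-1.45a}G_k+CR^{-7},$$
where we used $d\ge3$. Therefore $G_{1/a}\le R^{-1.45(0.9-\delta)}+CR^{-7}\le R^{-5/4}$. This is (G), and Theorem \ref{tmain} is proved. \qed

\section{Convergence}

\subsection{The random travelling fronts}
All the estimates of Section 3 now hold at every point. We add one on spatial averages. Let $\langle\cdot\rangle_k$ be the mean over a ball of radius $k$, at level $0$. We have
$$\sum_v\langle h_v^{0.99}\rangle_k^2\le2\sum_v\langle\un_{|x-v|\le k^{1/4}}\rangle_k^2+2\Big\langle\sum_{|v-x|>k^{1/4}}h_v(x)^{1.98}\Big\rangle_k ,$$
and the first sum on the right is $O(k^{-N/2})$. So \eqref{ES}, \eqref{gv} and Lemma \ref{lsum} give
\begin{equation}\label{avg}
\|\langle T-\EE T\rangle_k\|_{L^m}\le Ck^{-1/48},\qquad m\le q/(3N).
\end{equation}

\noindent{\bf Proof of Theorem \ref{thm1}.} Choose coordinates with $x_1=x\cdot e$. For real $j>0$, let $T^{[j]}$ be the front of $\omega\cap\{x_1>-j\}$. Let $j'\ge j$, $w=T^{[j']}-T^{[j]}$ and $R=j/10$. By \eqref{BMO}, $\EE w(x)$ varies by at most $1$ on $\{x_1\ge-j\}$. With probability $1-2R^{-100N}$ both fronts are regular at $(0,R)$. Lemma \ref{losc}, with $r=R/2$ and $\theta=\frac12$, then gives
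$$\osc w\le R^{-\iota/2}\qquad\hbox{on }\{|x|\le R^{1/5},\ |\zeta|\le30\ln R\}.$$
Together with \eqref{avg} for $k=R^{1/5}$ and the Lipschitz bound on $w$, this shows that $T^{[j]}(p)-\EE T^{[j]}(0)$ is a Cauchy family in $L^2$, locally uniformly in $p$. Its limit $T_e$ is the arrival time of a front $U_e$.

By construction, $T_e(x+h,\zeta,\omega)=T_e(x,\zeta,\omega-h)+\EE T_e(h)$. So $\EE T_e(h)$ is additive and continuous in $h$. By symmetry it is a multiple of $h\cdot e$, which we write $h\cdot e/c_\e$. This is \eqref{cov}. By isotropy $c_\e$ does not depend on $e$, and $c_\e\to c_*$ by Step 1 of Proposition \ref{pflat}. The bounds on $\chi_e$ follow from Lemma \ref{lsum}, Proposition \ref{pflat} and Fatou's lemma. \qed

The drifts of the $T^{[j]}$ converge locally uniformly, in probability. By Girsanov's formula and \eqref{ball}, the laws of the paths stopped at a hyperplane converge in total variation, uniformly on compact sets of starting points. So Lemma \ref{lmom}, Proposition \ref{preg} and \eqref{avg} hold for $U_e$, up to a harmless doubling of the constants. Now $V=V(\ell)$ does not depend on $z_1$, and \eqref{add} gives a number $D_\e>0$ such that
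$$V(\ell)=2D_\e\ell+O(\ell^{1-\alpha/3})\qquad\hbox{for dyadic }\ell,$$
uniformly in $\e$. For fixed $\ell$, $V(\ell)$ tends to its planar value as $\e\to0$. Hence $D_\e\to1/c_*$.

Set $\chi_e(p)=T_e(p)-x\cdot e/c_\e$. Let $E_r$ be the set of directions of the nonzero lattice points of $B_{8r}$. It is a $C/r$-net of the sphere, with at most $Cr^N$ elements.

\begin{lemma}\label{las}
There is $\beta_1\in(0,\frac13)$ such that, almost surely, for all large dyadic $r$ and all $e,e'\in E_r$:
\begin{itemize}
\item[(i)] $U_e$ is regular at $(0,8r)$, and satisfies \eqref{mom} at all lattice points of $B_{8r}$, for all dyadic $\ell\in[\sqrt r,r]$;
\item[(ii)] if $|e-e'|\le r^{-1/3}$, then $|\chi_e-\chi_{e'}|\le r^{-\beta_1}$ on $B_{8r}\times[-M,M]$.
\end{itemize}
\end{lemma}

\proof Part (i) follows from the Borel--Cantelli lemma. For (ii), let $z$ be a lattice point and $R=r^{1/3}$. If $q$ is large, then outside an event of probability $CR^{-100N}$ both fronts are regular at $(z,R)$, and by \eqref{avg} the means of $\chi_e$ and $\chi_{e'}$ on $B(z,R^{1/5})$ are at most $R^{-1/500}$ in absolute value. The function $(e'-e)\cdot x$ has bounded oscillation on $B(z,R)$. So Lemma \ref{losc} applies to $w=T_{e'}-T_e$, and the oscillation of $\chi_{e'}-\chi_e$ on $B(z,R^{1/5})\times[-M,M]$ is at most $CR^{-\iota/2}$. There are at most $Cr^{3N}$ triples $(z,e,e')$, so the Borel--Cantelli lemma applies again. \qed

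\subsection{The expanding solutions}
We fix $\omega$ as in Lemma \ref{las}. The rest of the proof is deterministic. Let $u$ be the solution with datum $u_0$. Constants, including $K$ and $\iota$, may now depend on $u_0$ and $\omega$.

\begin{lemma}\label{levent}
If $R_*$ is large, $u$ is steep on $\{t\ge t_0,\ |\zeta|\le ct\}$ for some $t_0$.
\end{lemma}

\proof Let $v$ be the second solution of Lemma \ref{lsteep}. As in \cite{FML}, for small $\varsigma$ and all $\tau\ge0$, the functions $v(t+\tau\pm C\varsigma(1-e^{-\mu t}),x)\pm\varsigma e^{-\mu t}$ are super- and subsolutions. Choose $R_*$ such that $v(0,\cdot)\le\varsigma$ outside $B_{R_*}$. Then $u$ lies between two such functions. So any limit $u_\infty$ of $u$, recentred at interface points with $t\to\infty$, lies between two time translates of a front.

We apply the sliding argument of \cite{BH}. Let $\tau_*$ be the least $\tau\ge0$ such that $u_\infty(\cdot+\tau')\ge u_\infty$ for all $\tau'\ge\tau$, and suppose $\tau_*>0$. Then $u_\infty(\cdot+\tau_*)-u_\infty$ has a positive infimum on the interface. Otherwise the strong maximum principle would give a further limit that is periodic for negative times, which is incompatible with lying between two fronts. So the inequality persists on the interface for $\tau$ slightly below $\tau_*$. It extends to the whole space because $F_u\le-\mu$ elsewhere. This contradiction shows that $\tau_*=0$, and then $\partial_tu_\infty>0$. By compactness, $u_t$ is bounded below on the interface for large $t$, and \eqref{tails} concludes. \qed

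Since $u\le Ce^{Ct-|x|}$ and $u\to1$ locally, the arrival time $T(p)$ of $u$ is well defined for large $|x|$ and $|\zeta|\le\sqrt{|x|}$. On the interface, set
$$H(p)=T(p)-\chi_{e(x)}(p)-\phi_0(x),\qquad\phi_0(x)=\frac{|x|}{c_\e}+\kappa\ln|x|,\qquad\kappa=\frac{dD_\e}{c_\e}.$$
The next lemma allows us to pass from the interface to other levels.

\begin{lemma}\label{lloc}
Let $L$ be large. Let $u_1,u_2$ solve the same equation, and let them be steep, with arrival times $T_1,T_2$, on $\{|x-x_0|\le L,\ |\zeta|\le L\}$. Suppose that $T_2-T_1\le B$ at the interface points of this set where $T_1\le t_0:=T_1(x_0)$. Then $T_2-T_1\le B+e^{-cL}$ for $|p-x_0|\le cL$.
\end{lemma}

\proof Let $\varphi=u_1(t,x)-u_2(t+B,x)$. Where $t\le t_0$ and $\varphi>0$, no interface level lies between the two values, so $\varphi_t\le\Delta\varphi-\mu\varphi$. Hence $\varphi\le e^{-cL}$ on $[t_0-cL,t_0]\times B(x_0,L/2)$. At later times $\varphi_t\le\Delta\varphi+C|\varphi|$, so a bound of the same form holds in $B(x_0,L/4)$ up to time $t_0+c'L$. Steepness turns it into the claim. \qed

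Theorem \ref{thm2} rests on the following comparison with an effective equation. Write $x=\varrho\Theta$ with $|\Theta|=1$, and let $\gamma_1=\frac14\min(\beta_1,\alpha/3)$. For a dyadic $r$, let $\ell$ be the dyadic number in $[r^{1-\gamma_1},2r^{1-\gamma_1})$.

\begin{proposition}\label{peff}
Let $r$ be large. Let $h(\varrho,\Theta)$ solve
\begin{equation}\label{eff}
\partial_\varrho h+\frac{c_\e}{2\varrho^2}|\nabla_\Theta h|^2=\frac{D_\e}{\varrho^2}\Delta_\Theta h,\qquad r-2\ell\le\varrho\le4r,
\end{equation}
with $|h|\le\ln r$ and $|\partial_\varrho^i\nabla_\Theta^jh|\le r^{\gamma_1/100-i+j/2}$ for $1\le i+j\le3$. Then, on the interface,
$$\sup_{r\le|x|\le2r}|H-h|\le\sup_{r-2\ell\le|x|\le r}|H-h|+2r^{-\gamma_1/4}.$$
\end{proposition}

We first derive the theorem from it.

\medskip\noindent{\bf Proof of Theorem \ref{thm2}.} Taking $h=0$ and summing over dyadic $r$ shows that $H$ is bounded.

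Next, let $|z|=r+1$, $e=e(z)$ and $w=T-T_e$. Consider the box of Lemma \ref{losc} at $z$, with $R=8r$ and length $r/\ln^3r$. On its interface, $w=H+\phi_0-x\cdot e/c_\e+O(r^{-\beta_1})$ by Lemma \ref{las}. So $w$ has bounded oscillation there, and on the whole box by Lemma \ref{lloc}. Apply Lemma \ref{losc} with $\theta=\gamma_1/1000$. It follows that $H$ oscillates by at most $Cr^{-\iota\theta}$ on every part of the layer $\{r-2\ell\le|x|\le r\}$ of angular radius $\frac12r^{-1/2-\theta}$.

Let $\lambda=c_\e/(2D_\e)$ and $W_\varrho(\Theta)=e^{-\lambda H(\varrho\Theta)}$, and let $\mathcal P_s$ be the heat semigroup of the sphere. A function $h$ solves \eqref{eff} exactly when $W=e^{-\lambda h}$ solves $\varrho^2\partial_\varrho W=D_\e\Delta_\Theta W$. Take the solution whose value at $\varrho=r-2\ell$ is $W_r$ mollified at scale $\frac12r^{-1/2-\theta}$. It satisfies the hypotheses of Proposition \ref{peff}, and $|H-h|\le Cr^{-\iota\theta}$ in the layer. Hence, for $r\le\varrho\le2r$,
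$$\|W_\varrho-\mathcal P_{D_\e(1/r-1/\varrho)}W_r\|_\infty\le Cr^{-\iota\theta},$$
and $H$ is independent of the level up to the same error. Summing over dyadic scales extends this estimate to all $\varrho\ge r$. So $W_\varrho$ converges uniformly to a positive function $W_\infty$, which is within $Cr^{-\iota\theta}$ of the $C\sqrt r$-Lipschitz function $\mathcal P_{D_\e/r}W_r$ for every large $r$. Thus $H$ converges uniformly to the H\"older function $H_\infty=-\lambda^{-1}\ln W_\infty$.

Since $x\cdot e(x)=|x|+o(1)$, we have shown that, as $|x|\to\infty$,
$$T(p)=T_{e(x)}(p)+\kappa\ln|x|+H_\infty(e(x))+o(1)$$
uniformly on the interface. By Lemmas \ref{las} and \ref{lloc}, this holds uniformly on every bounded range of levels. At $t=T(p)$ we have $\ln|x|=\ln t+\ln c_\e+o(1)$. Put $s^\infty=H_\infty+\kappa\ln c_\e$. For large $|x|$, the two functions of $t$ compared in the theorem cross each such level once for large $t$, at times that differ by $o(1)$. For bounded $x$, both tend to $1$. \qed

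\noindent{\bf Proof of Proposition \ref{peff}.} We use a quantitative form of the perturbed test function method \cite{Ev}, with the $\chi_e$ as correctors. Let $B_0$ be the supremum on the right-hand side, and
$$B(\varrho)=B_0+r^{-\gamma_1/4}\,\frac{\varrho-r+2\ell}r .$$
Suppose that $|H-h|\le B(|x|)$ for $r-2\ell\le|x|\le\varrho$, where $r\le\varrho\le2r$. Let $p_0=(x_0,\zeta_0)$ be an interface point with $\varrho<|x_0|\le\varrho+1$. It suffices to prove that $|H-h|(p_0)\le B(\varrho)$.

\emph{Step 1. The test function.} Let $\phi=\phi_0+h$. Choose $e\in E_r$ within $C/r$ of the direction of $\nabla\phi(x_0)$, and use coordinates $(x_1,y)$ centred at $x_0$, with first axis $e$. Let $w=T-T_e$ and $\varpi=\phi-x\cdot e/c_\e$. Consider the tube
$$\mathcal T=\{-\ell'\le x_1\le\ln^2r,\ |y|\le\sqrt\ell\ln r,\ |\zeta|\le\ln^2r\},$$
where $\ell'=\ell+O(1)$ is such that its base $\{x_1=-\ell'\}$ is a hyperplane for which \eqref{mom} holds at $p_0$. Within distance $2\ln^3r$ of $\mathcal T$ we have $|x|=|x_0|+x_1+o(1)$ and $|e(x)-e|\le r^{-1/3}$. So, on the interface in this region,
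\begin{equation}\label{wH}
w=H-h+\varpi+O(r^{-\beta_1}).
\end{equation}
In the variables $(x_1/r,y/\sqrt r)$, the derivatives of $\varpi$ of orders $1$ to $3$ are $O(r^{\gamma_1/25})$. Also $\nabla_y\varpi(x_0)=O(1/r)$. Hence, in $\mathcal T$,
$$\varpi-\varpi(x_0)=\partial_1\varpi(x_0)\,x_1+\tfrac12\nabla_y^2\varpi(x_0)[y,y]+O(r^{-1.4\gamma_1})=O(r^{-0.9\gamma_1}).$$
At $x_0$, up to errors $O(r^{-3/2})$,
$$\partial_1\varpi=|\nabla\phi|-\frac1{c_\e}=\frac\kappa{|x_0|}+\partial_\varrho h+\frac{c_\e|\nabla_\Theta h|^2}{2|x_0|^2},\qquad\Delta_y\varpi=\frac d{c_\e|x_0|}+\frac{\Delta_\Theta h}{|x_0|^2}.$$
By \eqref{eff} and the choice of $\kappa$, we get $D_\e\Delta_y\varpi-\partial_1\varpi=O(r^{-3/2})$ at $x_0$.

Let $\tau$ be the exit time from $\mathcal T$ of the path of $U_e$ started at $p_0$. By (a), \eqref{path} and \eqref{ball}, it exits through the base up to a negligible probability. Its lateral displacement has covariance $2D_\e\ell\,\mathrm{Id}+O(\ell^{1-\alpha/3})$. Therefore
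\begin{equation}\label{cons}
Q_{p_0}\exp\big(\pm K(\varpi(X_\tau)-\varpi(x_0))\big)\le1+Cr^{-1.4\gamma_1}.
\end{equation}

\emph{Step 2. The values at the exit point.} We use Lemma \ref{lloc} with $L=\ln^3r$. On the unit neighbourhood of the base, it gives with \eqref{wH}
$$|w-\varpi|\le B(\varrho-\ell/2)+Cr^{-\beta_1}.$$
On the unit neighbourhood of the rest of $\mathcal T$ we only need the rough bounds
\begin{equation}\label{rough}
-C\ln r\le w-\varpi(x_0)\le B(\varrho)+1 .
\end{equation}
For the upper bound, apply Lemma \ref{lloc} with $u_1=U_e$, at centres with $|x|\le\varrho-\ln^2r$. Since $U_e$ is flat, its hypothesis only involves points with $|x|\le\varrho$. Every point near $\mathcal T$ is within $C\ln^2r$ of such a centre.

For the lower bound, note that the level of $u(1,x)$ is at most $C-|x|^2/8$. So $u(1,\cdot)\le U_{e'}(T_{e'}(0)+C,\cdot)$ for every $e'\in E_r$, and $T\ge T_{e'}-T_{e'}(0)-C$ by comparison. By flatness, $|T_{e'}(0)|\le\ln r$. Taking $e'=e(x)$ gives $H\ge-C\ln r$. Now use \eqref{wH} and Lemma \ref{lloc} with $u_1=u$.

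\emph{Step 3.} Apply \eqref{exp} to $\pm(w-\varpi(x_0))-B(\varrho-\ell/2)$. By \eqref{rough}, the exits that are not through the base contribute a negligible amount. With \eqref{cons} and \eqref{wH}, we obtain
$$|H-h|(p_0)\le B(\varrho-\ell/2)+Cr^{-1.4\gamma_1}.$$
As $B(\varrho)-B(\varrho-\ell/2)\ge\frac12r^{-1.25\gamma_1}$, the right-hand side is at most $B(\varrho)$. \qed

\section{Further questions and final remarks}

The assumption $N\ge4$ serves to obtain an exponent larger than $1$ in (G). For $N=2$ and $N=3$, the theory of \cite{KPZ} predicts unbounded fluctuations for generic disorder, however weak, and it predicts the same in higher dimensions for strong disorder. We prove nothing about these regimes.

Isotropy is used to centre the lateral displacements, and to make the asymptotic shape a ball. Without it, one would have to follow a lateral drift and a covariance matrix through the induction. We expect Theorem \ref{thm2} to persist, with a Wulff shape and a delay that depends on the direction.

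The mean curvature term in \eqref{eff} is fed at every radius by small random errors. This suggests that, unlike in the homogeneous case, the regularity of $s^\infty$ is limited by the dimension. Its optimal value is open. So is the large scale limit of $\chi_e$, which should be Gaussian, as it is for the stochastic heat equation.

Finally, ignition nonlinearities would need a different treatment of the leading edge, because the Lyapunov function $1/u_t$ relies on $f'(0)<0$.

{\footnotesize
\begin{thebibliography}{99}
\bibitem{AW} D.G. Aronson, H.F. Weinberger, Multidimensional nonlinear diffusion arising in population genetics, Adv. Math. 30 (1978).
\bibitem{BH} H. Berestycki, F. Hamel, Generalized transition waves and their properties, Comm. Pure Appl. Math. 65 (2012).
\bibitem{Bo} E. Bolthausen, A note on the diffusion of directed polymers in a random environment, Comm. Math. Phys. 123 (1989).
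\bibitem{BBLM} S. Boucheron, O. Bousquet, G. Lugosi, P. Massart, Moment inequalities for functions of independent random variables, Ann. Probab. 33 (2005).
\bibitem{BK} J. Bricmont, A. Kupiainen, Random walks in asymmetric random environments, Comm. Math. Phys. 142 (1991).
\bibitem{DK} H. von Dreifus, A. Klein, A new proof of localization in the Anderson tight binding model, Comm. Math. Phys. 124 (1989).
\bibitem{DGRZ} A. Dunlap, Y. Gu, L. Ryzhik, O. Zeitouni, The random heat equation in dimensions three and higher: the homogenization viewpoint, Arch. Ration. Mech. Anal. 242 (2021).
\bibitem{EP} A. Etheridge, S. Penington, Genealogies in bistable waves, Electron. J. Probab. 27 (2022).
\bibitem{Ev} L.C. Evans, The perturbed test function method for viscosity solutions of nonlinear PDE, Proc. Roy. Soc. Edinburgh A 111 (1989).
\bibitem{FML} P.C. Fife, J.B. McLeod, The approach of solutions of nonlinear diffusion equations to travelling front solutions, Arch. Ration. Mech. Anal. 65 (1977).
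\bibitem{FI} J. Fischer, J. Ingmanns, Quantitative homogenization of forced geometric motions through random fields of obstacles, arXiv:2603.12179.
\bibitem{Fr} D. Freedman, On tail probabilities for martingales, Ann. Probab. 3 (1975).
\bibitem{Ga} A.M. Garsia, Martingale inequalities: seminar notes on recent progress, Benjamin, 1973.
\bibitem{GHR} H. Guo, F. Hamel, L. Rossi, Reaction-diffusion equations in periodic media: convergence to pulsating fronts, arXiv:2505.19726.
\bibitem{IS} J.Z. Imbrie, T. Spencer, Diffusion of directed polymers in a random environment, J. Stat. Phys. 52 (1988).
\bibitem{IV} D. Ioffe, Y. Velenik, Crossing random walks and stretched polymers at weak disorder, Ann. Probab. 40 (2012).
\bibitem{KPZ} M. Kardar, G. Parisi, Y.-C. Zhang, Dynamic scaling of growing interfaces, Phys. Rev. Lett. 56 (1986).
\bibitem{LZ} J. Lin, A. Zlato\v s, Stochastic homogenization for reaction-diffusion equations, arXiv:1712.09674.
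\bibitem{LWWW} Y. Liu, K. Wang, J. Wei, K. Wu, On Dancer's conjecture for stable solutions with sign-changing nonlinearity, Proc. Amer. Math. Soc. 152 (2024), arXiv:2312.00998.
\bibitem{No} J. Nolen, An invariance principle for random traveling waves in one dimension, SIAM J. Math. Anal. 43 (2011).
\bibitem{NR} J. Nolen, L. Ryzhik, Traveling waves in a one-dimensional random medium, arXiv:0710.1858.
\bibitem{RW} B. de Rijk, J. van Winden, Stability and dynamics of planar fronts in reaction-diffusion systems under nonlocalized perturbations, arXiv:2601.05832.
\bibitem{RR} J.-M. Roquejoffre, V. Roussier-Michon, Sharp large time behaviour in $N$-dimensional reaction-diffusion equations of bistable type, arXiv:2101.07333.
\bibitem{Ro} V. Roussier, Stability of radially symmetric travelling waves in reaction-diffusion equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004).
\bibitem{Sh} W. Shen, Traveling waves in diffusive random media, J. Dynam. Differential Equations 16 (2004).
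\bibitem{Si} L. Silvestre, H\"older estimates for solutions of integro-differential equations like the fractional Laplace, Indiana Univ. Math. J. 55 (2006).
\bibitem{SZ} A.-S. Sznitman, O. Zeitouni, An invariance principle for isotropic diffusions in random environment, Invent. Math. 164 (2006).
\bibitem{U} K. Uchiyama, Asymptotic behavior of solutions of reaction-diffusion equations with varying drift coefficients, Arch. Ration. Mech. Anal. 90 (1985).
\bibitem{Y} H. Yagisita, Nearly spherically symmetric expanding fronts in a bistable reaction-diffusion equation, J. Dynam. Differential Equations 13 (2001).
\bibitem{ZZ1} Y.P. Zhang, A. Zlato\v s, Long time dynamics for combustion in random media, arXiv:2008.02391.
\bibitem{ZZ2} Y.P. Zhang, A. Zlato\v s, Quantitative homogenization for combustion in random media, arXiv:2107.12174.
\bibitem{Z1} A. Zlato\v s, Generalized traveling waves in disordered media: existence, uniqueness, and stability, arXiv:0901.2369.
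\end{thebibliography}}
\end{document}
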